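\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sy}{\mathbb{S}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Homogenization with every exponent below one third]{Stochastic homogenization of fully nonlinear elliptic equations with every exponent below one third}
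\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that fully nonlinear, uniformly elliptic equations in a random medium with a finite range of dependence homogenize at the rate $\ep^\alpha$ for every $\alpha<\frac13$. The range of exponents depends neither on the dimension nor on the ellipticity ratio. We assume no convexity or smoothness of the operator and no extra regularity of the limit. This answers a question of Armstrong and Smart, and appears to be new even for periodic media. The proof combines an estimate for third derivatives along martingales on the graph of the gradient with a concentration argument in which the medium is resampled on thin plates.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and informal statement of the results}

We study the Dirichlet problem
\begin{equation}\label{e.uep}
F\Big(D^2u^\ep,\frac x\ep\Big)=f\ \text{ in }U,\qquad u^\ep=g\ \text{ on }\partial U,
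\end{equation}
where the uniformly elliptic operator $F$ is sampled from a stationary law with a finite range of dependence. Since $F$ need not be convex, the Isaacs equations of stochastic differential games are included. As $\ep\to0$, the function $u^\ep$ converges to the solution of a deterministic problem
\begin{equation}\label{e.u}
\bar F(D^2u)=f\ \text{ in }U,\qquad u=g\ \text{ on }\partial U.
\end{equation}
Our subject is the speed of this convergence.

Convergence was proved for linear equations by Papanicolaou and Varadhan \cite{PV} and Yurinski\u{\i} \cite{Y}, and in general by Caffarelli, Souganidis and Wang \cite{CSW}. Caffarelli and Souganidis \cite{CS2} found a rate slower than any power in random media, and a small power in periodic media. Armstrong and Smart \cite{AS} then obtained a rate $\ep^\alpha$ in random media. Their exponent is not explicit, and depends on the ellipticity ratio $\Lambda$ through the constants of the Krylov--Safonov theory. They single out the size of $\alpha$ as the main problem left open, and ask whether it can be made to depend only on the dimension and on the ellipticity of $\bar F$ \cite[Section 7.2]{AS}.

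Since then, sharp estimates have been obtained for linear equations in product environments \cite{AL,GT}. Algebraic rates have been extended to parabolic equations \cite{LS} and to degenerate linear ones \cite{HM}. For nonlinear periodic equations, explicit rates are known under convexity \cite{CM,KL}, or under a Cordes condition when $u\in C^{2,\theta}$ \cite{ST}. We know of no published explicit exponent for general nonconvex operators, even periodic ones.

We show, under exactly the hypotheses of \cite{AS}, that
\[
\sup_U|u^\ep-u|\le C\ep^\alpha\qquad\text{for every }\alpha<\tfrac13,
\]
outside an event of stretched exponentially small probability. Thus the exponent need depend on neither ellipticity ratio, nor on the dimension.

There are two obstacles. The first is deterministic. Without convexity $u$ need not be $C^2$ \cite{NV}, and the earlier proofs use a bound for $D^3u$ in $L^p(dx)$ with a tiny $p>0$ \cite{CS1,ASS}. We replace Lebesgue measure by a measure adapted to the error. Testing $u^\ep$ against all small translates of $u$ and applying the minimax theorem, we bound the error by an expectation over a martingale $X$ for which $Du(X)$ is also a martingale, up to a bounded drift. The pair $(X,Du(X))$ moves in $\R^{2d}$ but stays on a graph of dimension $d$. Alexandrov's estimate in $\R^{2d}$ limits the time it can spend where this graph is curved. Roughly speaking, we find that $D^3u\in L^{1/2}$ for the occupation measure of $X$, whatever $d$ and $\Lambda$ may be.

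The second obstacle is probabilistic. The solution is neither a convex nor a smooth function of the medium, and its sensitivity to the medium involves second derivatives that are not known to be bounded. For Hamilton--Jacobi equations one can obtain concentration by revealing the medium in layers \cite{ACS,DSZ}. Here we use thin plates of intermediate width instead. A coupling due to Marton \cite{M} shows that any two events which are not too unlikely contain media differing on few plates. The deterministic theory bounds the effect of changing one plate, and the Alexandrov--Bakelman--Pucci (ABP) estimate adds up these effects. The deterministic and probabilistic estimates then improve each other, starting from the exponent of \cite{AS}.

\subsection{Hypotheses and review of known results}

Fix $d\ge2$ and $\Lambda>1$. Equations are understood in the viscosity sense \cite{CC,CIL}. For $A$ in the space $\Sy$ of symmetric matrices, put
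\[
\Pu^+(A)=-\tr A_++\Lambda\tr A_-,\qquad \Pu^-(A)=-\Lambda\tr A_++\tr A_- .
\]
Let $\Omega$ be the set of $F:\Sy\times\R^d\to\R$ such that $F(0,\cdot)$ is bounded,
\[
\Pu^-(A-B)\le F(A,x)-F(B,x)\le\Pu^+(A-B),
\]
and $|F(A,x)-F(A,y)|\le C(1+|A|)|x-y|^\theta$ for some $C$ and some $\theta\in(\frac12,1]$. The last condition only serves to guarantee the comparison principle. Let $\bar\Omega$ consist of the $F\in\Omega$ that do not depend on $x$. For $V\subseteq\R^d$, let $\mathcal F(V)$ be the $\sigma$-algebra generated by the maps $F\mapsto F(A,x)$ with $x\in V$. We consider probability measures $\P$ on $(\Omega,\mathcal F(\R^d))$ such that:
\begin{itemize}
\item[(P1)] $\sup_x|F(0,x)|\le K_0$ almost surely, for a constant $K_0>0$;
\item[(P2)] $\P$ is invariant under translations by $\Z^d$;
\item[(P3)] $\mathcal F(V)$ and $\mathcal F(V')$ are independent whenever $V,V'$ are Borel sets at distance at least $1$.
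\end{itemize}

\begin{theorem}[{\cite[Theorem 1.2]{AS}}]\label{t.AS}
Assume \textup{(P1)--(P3)}. There exist $\bar F\in\bar\Omega$ with $|\bar F(0)|\le K_0$, and $\alpha_0(d,\Lambda)>0$, such that for every bounded smooth domain $U$, all Lipschitz $f,g$ and all $\ep\in(0,1]$,
\[
\P\Big[\sup_U|u^\ep-u|\ge C\ep^{\alpha_0}\Big]\le C\exp(-\ep^{-1}).
\]
Here $C$ depends only on $d,\Lambda,K_0,U$ and the $C^{0,1}$ norms of $f$ and $g$.
\end{theorem}

This characterizes $\bar F$. In particular, the effective operator of $t^{-1}(F(A+t\,\cdot,\cdot)-s)$ is $t^{-1}(\bar F(A+t\,\cdot)-s)$.

We use three standard facts, with $\sigma\in(0,1)$ and $C$ depending on $(d,\Lambda)$; see \cite[Chapters 4 and 5]{CC}.
\begin{itemize}
\item[(E1)] If $F(D^2v,x)\le f_1$ and $F(D^2w,x)\ge f_2$ with $f_1,f_2$ continuous, then $\Pu^-(D^2(v-w))\le f_1-f_2$. This follows from the comparison principle.
\item[(E2)] If $\Pu^-(D^2v)\le m$ and $\Pu^+(D^2v)\ge-m$ in $B_{2t}$, then $t^\sigma[v]_{C^\sigma(B_t)}\le C(\osc_{B_{2t}}v+mt^2)$. If these inequalities hold in a bounded smooth domain $U$ and $v=g$ on $\partial U$, then
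\[
|v(x)-g(x_0)|\le C(U)(m+\Lip g)|x-x_0|^{1/2}\qquad(x\in U,\ x_0\in\partial U).
\]
\item[(E3)] If $G\in\bar\Omega$, $\Lip f\le b$ and $G(D^2u)=f$ in $B_{2t}(x)$, then $\sup_{B_t(x)}|Du|\le C(t^{-1}\osc_{B_{2t}(x)}u+bt^2)$. Moreover, for every quadratic polynomial $P$,
\begin{equation}\label{e.reg}
t^\sigma[Du-DP]_{C^\sigma(B_t(x))}\le C\big(\osc_{B_{2t}(x)}(Du-DP)+bt^2\big).
\end{equation}
\end{itemize}
The oscillation of a vector field is the diameter of its image.

\subsection{Statement of the main results}

\begin{theorem}\label{t.main}
Assume \textup{(P1)--(P3)}. Let $0<\alpha<\frac13$ and let $U$ be a bounded smooth domain. There exist $c(d,\Lambda,\alpha)>0$ and $C(d,\Lambda,\alpha,U)$ such that the following holds for each $\ep\in(0,1]$, with probability at least $1-C\exp(-\ep^{-c})$. For all data with $\|f\|_{C^{0,1}(U)}+\|g\|_{C^{0,1}(\partial U)}\le K_0$, the solutions of \eqref{e.uep} and \eqref{e.u} satisfy
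\[
\sup_U|u^\ep-u|\le CK_0\,\ep^\alpha .
\]
\end{theorem}

The bound on the data is no restriction, since $K_0$ may be increased. A point mass at a $\Z^d$-periodic operator satisfies (P1)--(P3), so the same rate holds in periodic homogenization. We do not prove that $\frac13$ is optimal; see Section~\ref{s.remarks}.

Along the way we obtain an explicit rate for the cell problem. Let $\chi_L$ solve
\[
F(D^2\chi_L,x)=\bar F(0)\ \text{ in }B_L,\qquad \chi_L=0\ \text{ on }\partial B_L.
\]

\begin{theorem}\label{t.cell}
For every $\gamma\in(0,\frac12)$ there are $c,C>0$, depending only on $(d,\Lambda,\gamma)$, such that for every $\P$ satisfying \textup{(P1)--(P3)} and every $L\ge1$,
\begin{equation}\label{e.cell}
\P\Big[\sup_{B_L}|\chi_L|>CK_0L^{2-\gamma}\Big]\le C\exp(-L^c).
\end{equation}
\end{theorem}

\subsection{Outline of the paper}

Section~\ref{s.mart} contains the martingale estimate. In Section~\ref{s.comp} we use it to show that a rate $\gamma<\frac12$ for the cell problem gives every rate below $\gamma/(1+\gamma)$ for general data. Both sections are deterministic as far as the medium is concerned. In Section~\ref{s.conc} we show that any rate $\gamma<\frac12$ for the cell problem can be improved. The theorems are deduced in Section~\ref{s.proofs}, and Section~\ref{s.remarks} discusses what remains open.

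\section{Martingales on the graph of the gradient}\label{s.mart}

\subsection{Statement of the estimate}

Given $b\ge0$ and $u\in C^1(\bar B_r(x))$, define
\begin{equation}\label{e.ak}
a(x,r):=br+\frac1r\min_P\sup_{B_r(x)}|Du-DP|,\qquad
k(x,r):=1+br+\frac1r\osc_{B_r(x)}Du,
\end{equation}
where $P$ ranges over quadratic polynomials. Thus $k$ measures the Hessian at scale $r$, and $a\le k$ measures its oscillation. If $B_t(y)\subseteq B_r(x)$, then
\begin{equation}\label{e.mono}
a(y,t)\le\frac rt\,a(x,r),\qquad k(y,t)\le\frac rt\,k(x,r).
\end{equation}
In this section $b=1$. Our processes have finitely many possible moves at each step. We write $\bE_j$ for conditional expectation at time $j$ and $\Delta$ for the increment from $j$ to $j+1$.

\begin{definition}\label{d.adm}
Let $0<\rho\le\frac1{100}$. A pair $(u,X)$ is \emph{$\rho$-admissible} if:
\begin{itemize}
\item $u\in C^1(B_1)$, $|Du|\le1$, and \eqref{e.reg} holds with $b=1$ whenever $B_{2t}(x)\subseteq B_1$;
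\item $(X_j)$ starts at a point of $\bar B_{1/2}$, is stopped on leaving $B_{3/4}$, and until then satisfies
\[
|\Delta X|\le\rho,\quad \bE_j\Delta X=0,\quad \bE_j[\Delta X\otimes\Delta X]\ge\frac{\rho^2}{4d\Lambda}I,\quad \big|\bE_j[\Delta Du(X)]\big|\le\rho^2 .
\]
\end{itemize}
\end{definition}

\begin{proposition}\label{p.mart}
For every $\eta\in(0,\frac12)$ there is $C(d,\Lambda,\eta)$ with the following property. If $(u,X)$ is $\rho$-admissible, $T$ is the exit time from $\bar B_{1/2}$, and $\rho\le r\le\frac1{100}$, then
\begin{align}
\bE\sum_{j<T}\rho^2\,a(X_j,r)^{1/2}&\le Cr^{1/2-\eta},\label{e.third}\\
\bE\sum_{j<T}\rho^2\,k(X_j,r)^2&\le C.\label{e.second}
\end{align}
\end{proposition}

\subsection{Two lemmas}

Optional stopping for $|X|^2$ shows that the expected exit time from $B_{3/4}$ is at most $C\rho^{-2}$. Likewise, if $\tau$ is the first exit after time $i$ from a ball of radius $t\ge\rho$ centered at $X_i$ and contained in $B_{3/4}$, then
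\begin{equation}\label{e.exit}
ct^2\le\rho^2\,\bE_i[\tau-i]\le Ct^2 .
\end{equation}

\begin{lemma}\label{l.hit}
For every $\delta>0$ there is $c_\delta>0$ with the following property. Let $x=X_i$, $B_{4t}(x)\subseteq B_{3/4}$ and $\rho\le c_\delta t$, and let $\tau$ be the first exit from $B_{3t}(x)$ after time $i$. Suppose that $\psi(x)=0$ and
\[
t^\sigma[\psi]_{C^\sigma(B_{4t}(x))}\le H,\qquad \sup_{B_t(x)}|\psi|\ge\delta H,\qquad \big|\bE_j[\Delta\psi(X)]\big|\le h\rho^2\quad(i\le j<\tau).
\]
Then $\bE_i[\psi(X_\tau)_+]\ge c_\delta H-Cht^2$.
\end{lemma}

\begin{proof}
There are $y\in B_t(x)$ and $\theta(\delta)\in(0,1)$ such that $|\psi|\ge\delta H/4$ in $B_{\theta t}(y)$. If $p(d,\Lambda)$ is large and $\rho\le c\theta t$, Taylor's formula shows that $|X_j-y|^{-p}$ is a submartingale while $X_j\in B_{2t}(y)\setminus B_{\theta t}(y)$. Hence $X$ visits $B_{\theta t}(y)$ before time $\tau$ with probability at least $c(\delta)$. Since $|\psi(X_j)|+h\rho^2j$ is a submartingale, \eqref{e.exit} gives $\bE_i|\psi(X_\tau)|\ge c(\delta)H-Cht^2$. Also $|\bE_i\psi(X_\tau)|\le Cht^2$, and $2\psi_+=|\psi|+\psi$.
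\end{proof}

The next lemma is a discrete form of Krylov's estimate \cite[Chapter 2]{K}, with the same proof by the Monge--Amp\`ere equation. We write $h_\cK(q)=\max_{z\in\cK}q\cdot z$.

\begin{lemma}\label{l.count}
Let $(Z_i)$ be a process in $B_R\subseteq\R^n$ with $\bE\sum_i|\bE_i\Delta Z|\le R$. Let $S\subseteq B_R$ be a Borel set and $\nu>0$. Call step $i$ \emph{full} if there is a symmetric convex body $\cK$, depending on the past, such that
\[
|\cK|\ge\nu,\qquad Z_i+\cK\subseteq S,\qquad \bE_i[(q\cdot\Delta Z)_+]\ge2h_\cK(q)\quad\text{for all }q\in\R^n .
\]
Then the expected number of full steps is at most $C(n,R)\,|S|^{1/n}\nu^{-2/n}$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the convex Alexandrov solution of $\det D^2\Psi=\mathbf 1_S$ in $B_{2R}$ with zero boundary values. By Alexandrov's estimate, $|\Psi|+|D\Psi|\le C|S|^{1/n}$ in $B_R$; see \cite[Chapter 1]{G}. Choose $q_i\in\partial\Psi(Z_i)$ and set
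\[
\Psi_i(z)=\Psi(Z_i+z)-\Psi(Z_i)-q_i\cdot z\ge0,\qquad \Gamma_i=\bE_i[\Psi_i(\Delta Z)] .
\]
Telescoping gives $\bE\sum_i\Gamma_i\le C|S|^{1/n}$.

Suppose step $i$ is full and $q\in\partial\Psi_i(y)$ for some $y\in\cK$. Then $\Psi_i(z)\ge q\cdot(z-y)$, so $\Psi_i(z)\ge(q\cdot z)_+-h_\cK(q)$ and $\Gamma_i\ge h_\cK(q)$. Thus $\partial\Psi_i(\cK)\subseteq\Gamma_i\cK^\circ$, where $\cK^\circ$ is the polar body. By John's lemma $|\cK||\cK^\circ|\le C$. Therefore $|\cK|=|\partial\Psi_i(\cK)|\le C\Gamma_i^n/|\cK|$, that is, $\Gamma_i\ge c\nu^{2/n}$.
\end{proof}

\subsection{The proof of Proposition \ref{p.mart}}

Lemma~\ref{l.count} is effective where the graph of $Du$ is curved in all normal directions. If it is nearly flat in one of them, then, because $Du$ is a gradient, $u$ nearly depends on one variable fewer. This suggests an induction on the number of variables.

\begin{proof}[Proof of \eqref{e.third}]
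Put $q=2(1+\sigma)/\sigma$. For $n=0,\dots,d$, let $(S_n)$ be the assertion that \eqref{e.third} holds for every $\eta$ under the following additional hypothesis:
\begin{quote}
there is a subspace $W$ of codimension $n$ such that, for each unit vector $\xi\in W$, the function $\xi\cdot Du$ is within $r^q$ of an affine function in $B_1$.
\end{quote}
The hypothesis is empty for $n=d$. We prove $(S_n)$ by induction.

\emph{Step 1. Decoupling.} Let $\pi$ be the orthogonal projection onto $V=W^\perp$. Integrating $Du$ along the segment from $\pi y$ to $y$ gives
\[
u(y)=u(\pi y)+Q(y)+O(r^q)\quad\text{in }B_1,
\]
with $Q$ a quadratic polynomial with bounded coefficients. By \eqref{e.reg}, the remainder is bounded in $C^{1,\sigma}(B_{7/8})$. By interpolation, its gradient is $O(r^{q\sigma/(1+\sigma)})=O(r^2)$ there. Subtracting $Q$ from $u$ does not affect $a$, \eqref{e.reg}, the hypothesis on $W$, or the drift of $Du(X)$. We may thus assume that $|Du|\le C$ and
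\begin{equation}\label{e.dec}
|Du(y)-g(\pi y)|\le Cr^2\quad\text{in }B_{7/8},
\end{equation}
for a continuous map $g$ with values in $V$. If $n=0$, this gives $a(X_j,r)\le Cr$ and proves $(S_0)$. Now let $n\ge1$ and assume $(S_{n-1})$.

\emph{Step 2. Thin and thick points.} Let $T_s$ be the exit time from $\bar B_{1/2+s}$ and put
\[
\mathsf I(s)=\bE\sum_{j<T_s}\rho^2a(X_j,s)^{1/2},\qquad s\le\tfrac1{100}.
\]
Fix a large $N\ge100$. We write $C_N,c_N$ for constants that may depend on it. Let $C_Nr\le t\le\frac1{1200}$, with $C_N\ge N$ large. Call $x$ \emph{thin} if, for some unit vector $\xi\in V$, the function $\xi\cdot Du$ is within $N^{-q}t\,a(x,8t)$ of an affine function in $B_t(x)$. Otherwise call $x$ \emph{thick}.

Set $\tau_0=0$, $x_i=X_{\tau_i}$ and $a_i=a(x_i,8t)\ge8t$. As long as $\tau_i<T_{t/N}$, let $\tau_{i+1}$ be the next exit from $\bar B_{t/2}(x_i)$ if $x_i$ is thin, and from $B_{3t}(x_i)$ if $x_i$ is thick. Sums over $i$ run over these indices. We have $\tau_{i+1}\le T_{12t}$, and $a_i\le2a(X_j,12t)$ for $\tau_i\le j<\tau_{i+1}$. So \eqref{e.exit} yields
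\begin{equation}\label{e.sumai}
\bE\sum_it^2\le C,\qquad \bE\sum_it^2a_i^{1/2}\le C\,\mathsf I(12t).
\end{equation}

Suppose $x_i$ is thin. Let $P$ attain the minimum defining $a_i$, and set $\tilde u(y)=(u-P)(x_i+ty)/(8a_it^2)$. Together with the rescaled process, $\tilde u$ forms a $(\rho/t)$-admissible pair. It satisfies the hypothesis of $(S_{n-1})$ at scale $1/N$ with the subspace $W\oplus\R\xi$, because $r^q\le N^{-q}t^2\le N^{-q}ta_i$. Applying $(S_{n-1})$ with $\eta/2$, we obtain
\[
\bE_{\tau_i}\sum_{\tau_i\le j<\tau_{i+1}}\rho^2a(X_j,t/N)^{1/2}\le C_\eta N^{-1/2+\eta/2}\,t^2a_i^{1/2},
\]
with $C_\eta$ independent of $N$. If $x_i$ is thick, the left side is at most $C_Nt^2a_i^{1/2}$ by \eqref{e.mono}. Hence
\begin{equation}\label{e.rec}
\mathsf I(t/N)\le C_\eta N^{-1/2+\eta/2}\,\mathsf I(12t)+C_N\,\bE\sum_{x_i\text{ thick}}t^2a_i^{1/2}.
\end{equation}

\emph{Step 3. Counting the thick points.} Fix a dyadic number $\lambda$ with $C_Nt\le\lambda\le C/t$, and let $x=x_i$ be thick with $\lambda/2<a_i\le\lambda$. Let $P$ be as above and $B=\pi\,D^2P\,\pi$. By \eqref{e.dec}, $Du(x+z)-Du(x)$ differs from $\pi(Du(x+\pi z)-Du(x))$ by $O(r^2)$. Therefore
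\begin{equation}\label{e.flat}
|Du(x+z)-Du(x)-Bz|\le C\lambda t\qquad(|z|<8t).
\end{equation}
For $\zeta,\xi\in V$, consider
\[
\psi(x+z)=\zeta\cdot z+\xi\cdot\big(Du(x+z)-Du(x)-Bz\big).
\]
By \eqref{e.reg} and \eqref{e.flat}, $\psi$ satisfies the H\"older bound of Lemma~\ref{l.hit} with $H=C(t|\zeta|+\lambda t|\xi|)$. Thickness and \eqref{e.flat} give
\[
\sup_{B_t(x)}|\psi|\ge\max\big\{\tfrac12N^{-q}\lambda t|\xi|,\ t|\zeta|-C\lambda t|\xi|\big\}\ge c_NH .
\]
We apply that lemma with $h=|\xi|$. Since $\lambda\ge C_Nt$, the term $Cht^2$ can be absorbed, and
\[
\bE_{\tau_i}[\psi(x_{i+1})_+]\ge2c_N(t|\zeta|+\lambda t|\xi|).
\]

Put $Z_i=(\pi x_i,\pi Du(x_i))\in V\times V$. Then $\psi(x_{i+1})=(\zeta-B\xi,\xi)\cdot(Z_{i+1}-Z_i)$. The last display is therefore the third condition of Lemma~\ref{l.count} for the body
\[
\cK=\{(z,Bz+p):z,p\in V,\ |z|\le c_Nt,\ |p|\le c_N\lambda t\},
\]
whose volume is comparable to $(\lambda t^2)^n$, with constants depending on $N$. By \eqref{e.dec} and \eqref{e.flat},
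\[
Z_i+\cK\subseteq S:=\{(y,p)\in V\times V:|y|<\tfrac78,\ |p-g(y)|\le C\lambda t\}.
\]
The set $S$ is bounded and $|S|\le C(\lambda t)^n$. The process $Z$ is bounded, and so is its expected total drift. By Lemma~\ref{l.count} in dimension $2n$, the expected number of such indices $i$ is at most $C_N(\lambda t)^{1/2}(\lambda t^2)^{-1}$. They contribute at most $C_Nt^{1/2}$ to the last term of \eqref{e.rec}.

There are at most $C\log(1/t)$ values of $\lambda$. The indices with $a_i\le C_Nt$ contribute at most $C_Nt^{1/2}$ by \eqref{e.sumai}. So the last term of \eqref{e.rec} is at most $C_Nt^{1/2}\log(1/t)$.

\emph{Step 4. Iteration.} Choose $N$ so that $C_\eta N^{-1/2+\eta/2}\le\frac12(12N)^{-1/2+\eta}$. Then $\mu(s)=s^{-1/2+\eta}\mathsf I(s)$ satisfies
\[
\mu\big(s/(12N)\big)\le\tfrac12\mu(s)+C\qquad\text{for }Cr\le s\le\tfrac1{100},
\]
and $\mu(\frac1{100})\le C$. Hence $\mu(s)\le C$ for some $s\in[r,Cr]$. By \eqref{e.mono} we get $\mathsf I(r)\le Cr^{1/2-\eta}$, which proves $(S_n)$.
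\end{proof}

\begin{proof}[Proof of \eqref{e.second}]
Put $\mathsf J(s)=\bE\sum_{j<T_s}\rho^2k(X_j,s)^2$. Fix a small $\delta>0$, and let $C_\delta\rho\le t\le\frac1{1200}$. Now call $x$ thin if $k(x,t)\le\delta k(x,8t)$, and thick otherwise. Define $\tau_i$ and $x_i$ as before, up to time $T_{t/2}$, and set $k_i=k(x_i,8t)$. As in \eqref{e.sumai}, $\bE\sum_it^2k_i^2\le C\mathsf J(12t)$.

By \eqref{e.mono} and \eqref{e.exit}, a thin point contributes at most $C\delta^2t^2k_i^2$ to $\mathsf J(t/2)$, and a thick one at most $Ct^2k_i^2$. Suppose $x_i$ is thick and $k_i\ge C_\delta$. Then $\osc_{B_t(x_i)}Du\ge\delta tk_i/2$. Lemma~\ref{l.hit}, applied to a suitable component of $Du-Du(x_i)$ with $H=Ctk_i$, gives $\bE_{\tau_i}|Du(x_{i+1})-Du(x_i)|\ge c_\delta tk_i$. So at every thick point
\[
t^2k_i^2\le C_\delta\big(t^2+\bE_{\tau_i}|Du(x_{i+1})-Du(x_i)|^2\big).
\]
The expected sum of the right side is at most $C_\delta$, as one sees by telescoping $|Du(x_i)|^2$ and using the bounds on $Du$ and its drift. Thus $\mathsf J(t/2)\le C\delta^2\mathsf J(12t)+C_\delta$. Fix $\delta$ with $C\delta^2\le\frac12$, iterate, and use \eqref{e.mono}.
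\end{proof}

\section{Comparison with approximate supersolutions}\label{s.comp}

In this section we fix exponents with
\begin{equation}\label{e.exps}
0<\beta\le\tfrac13,\qquad 0<\gamma(1-\beta)<\beta .
\end{equation}
In particular $\gamma<\frac12$. Constants may depend on $(d,\Lambda,\beta,\gamma)$. We write
\[
\cE(a,s):=(a+s)^\beta s^{1-\beta}.
\]
Let $G\in\bar\Omega$ and let $f:\R^d\to\R$ satisfy $\Lip f\le b$. The following notion is a variant of the $\delta$-viscosity solutions of Caffarelli and Souganidis \cite{CS1,CS2}.

\begin{definition}\label{d.super}
A function $v\in C(U)$ is an \emph{$(\ep,\gamma)$-supersolution} of $G=f$ if
\[
\max_{\bar B}(P-v)\le\max_{\partial B}(P-v)+(1+|D^2P|)\,r^2(\ep/r)^\gamma
\]
for every ball $B$ of radius $r\ge\ep$ with $\bar B\subseteq U$, and every quadratic polynomial $P$ with $|D^2P|\le\ep^{-3}$ and $G(D^2P)\le\min_{\bar B}f$.
\end{definition}

\subsection{The interior estimate}

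We extend this inequality from polynomials to solutions. A \emph{test function} on $\bar B_r(x)\subseteq U$ is a function $u\in C^1(\bar B_r(x))$ with $r^2k(x,r)\le1$ which solves an equation $G'(D^2u)=f'$ in $B_r(x)$, where
\[
G'\in\bar\Omega,\qquad \Lip f'\le b,\qquad G'(M)-f'(y)\ge G(M)-f(y)\quad\text{on }\Sy\times\bar B_r(x).
\]
An $(\ep,\gamma)$-supersolution of $G=f$ is then also one of $G'=f'$ on this ball. Define
\[
\mathcal D(u;x,r):=r^{-2}\Big(\max_{\bar B_r(x)}(u-v)-\max_{\bar B_r(x)\setminus B_{r/2}(x)}(u-v)\Big).
\]

\begin{proposition}\label{p.int}
There are $\ep_0,C>0$ with the following property. Let $\ep\le\ep_0$ and let $v$ be an $(\ep,\gamma)$-supersolution of $G=f$. Then for every $r\ge\ep$ and every test function $u$ on $\bar B_r(x)$,
\[
\mathcal D(u;x,r)\le C\,\cE(a,s),\qquad\text{where }a=a(x,r),\quad s=k(x,r)(\ep/r)^\gamma .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. A crude bound.} Write $k=k(x,r)$. Let $P$ attain the minimum in \eqref{e.ak}, with $P(x)=u(x)$. Then $|u-P|\le ar^2$ and $|D^2P|\le Ck$. Touching $u$ by translates of $P\pm3a|\cdot-x|^2$ shows that
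\begin{equation}\label{e.GP}
|G'(D^2P)-f'(x)|\le Ca .
\end{equation}
Since $k\le\ep^{-2}$, Definition~\ref{d.super} applies to $P+Ca|\cdot-x|^2$ if $\ep_0$ is small. This gives
\begin{equation}\label{e.crude}
\mathcal D(u;x,r)\le C(a+s).
\end{equation}
As $a\le k$ and $r\le1$, it follows that for fixed $v$ and $\ep$ the supremum of $\mathcal D/\cE$ over all balls and test functions is finite.

\emph{Step 2. Blow-up.} Suppose there is a sequence $(v_n,\ep_n,G_n,f_n,b_n)$ for which these suprema $C_n$ tend to infinity. Choose test functions $u_n$ on $\bar B_{r_n}(x_n)$ with
\begin{equation}\label{e.ext}
\mathcal D_n\ge\tfrac12C_n\,\cE(a_n,s_n).
\end{equation}
By \eqref{e.crude}, $s_n/a_n\to0$, and hence $\ep_n/r_n\to0$. With $P_n$ as in Step 1, define on $\bar B_1$
\[
\tilde u_n(y)=\frac{(u_n-P_n)(x_n+r_ny)}{a_nr_n^2},\qquad
\tilde v_n(y)=\frac{(v_n-P_n)(x_n+r_ny)}{a_nr_n^2}+c_n .
\]
The constant $c_n$ is chosen so that the maximum of $\tilde u_n-\tilde v_n$ over $\bar B_1\setminus B_{1/2}$ is $0$. Its maximum over $\bar B_1$ is then $\theta_n:=\mathcal D_n/a_n\in(0,C]$, and is attained in $B_{1/2}$.

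We have $|D\tilde u_n|\le1$ and $\tilde G_n(D^2\tilde u_n)=\tilde f_n$, where
\[
\tilde G_n(M)=\frac{G_n'(D^2P_n+a_nM)-f_n'(x_n)}{a_n},\qquad
\tilde f_n(y)=\frac{f_n'(x_n+r_ny)-f'_n(x_n)}{a_n}.
\]
Here $\Lip\tilde f_n\le1$, and $|\tilde G_n(0)|\le C$ by \eqref{e.GP}. Along a subsequence, $\tilde G_n\to G_\infty$ and $\tilde f_n\to f_\infty$ locally uniformly, and $\tilde u_n\to u$ in $C^1_{\rm loc}(B_1)$. The limit solves $G_\infty(D^2u)=f_\infty$, so it satisfies the first condition of Definition~\ref{d.adm}.

\emph{Step 3. We show that $\theta_n\to0$.} Fix a ball $B\Subset B_1$ and a quadratic polynomial $Q$ with $G_\infty(D^2Q)<\min_{\bar B}f_\infty$. For large $n$, Definition~\ref{d.super} gives
\[
\max_{\bar B}(Q-\tilde v_n)\le\max_{\partial B}(Q-\tilde v_n)+C(B,Q)\,s_n/a_n .
\]
The restriction on the Hessian is satisfied because $k_n\le r_n^{-2}=o(\ep_n^{-2})$. It follows that the lower half-relaxed limit $v_*$ of $\tilde v_n$ is a viscosity supersolution of $G_\infty=f_\infty$. Since $v_*\ge u$ on $\partial B_{3/4}$, comparison gives $v_*\ge u$ in $B_{3/4}$. Hence $\theta_n\to0$.

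\emph{Step 4. Linearization.} Let $w$ be the upper half-relaxed limit of $w_n=(\tilde u_n-\tilde v_n)/\theta_n$. It is upper semicontinuous, with values in $[-\infty,1]$. We have $w\le0$ for $\frac12<|y|<1$, and $w(y_*)=1$ for some $y_*\in\bar B_{1/2}$. From now on $a(y,\rho)$ and $k(y,\rho)$ refer to $u$, with $b=1$.

Fix a small $\rho>0$ and consider the convex cone
\[
\mathcal C=\{(\xi,\zeta,M)\in\R^d\times\R^d\times\Sy:\Pu^+(M)+|\xi|\le0\}.
\]
We claim that for all $y\in B_{3/4}$ and $(\xi,\zeta,M)\in\mathcal C$,
\begin{equation}\label{e.lin}
w(y)\le\max_{\rho/2\le|z|\le\rho}\Big(w(y+z)+\xi\cdot\big(Du(y+z)-Du(y)\big)+\zeta\cdot z+\tfrac12z\cdot Mz\Big)+\rho^2h(y),
\end{equation}
where
\[
h(y)=C\rho^{-\gamma(1-\beta)}a(y,\rho)^\beta k(y,\rho)^{1-\beta}
\]
and $C$ is independent of $\rho,\xi,\zeta,M$.

Choose $y_n\to y$ with $w_n(y_n)\to w(y)$, along a subsequence, and set
\[
\hat u_n(x)=\tilde u_n(x+\theta_n\xi)+\theta_n\big(\zeta\cdot(x-y)+\tfrac12(x-y)\cdot M(x-y)\big).
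\]
Let $u_n'(x_n+r_nx)=P_n(x_n+r_nx)+a_nr_n^2\hat u_n(x)$. This function solves the equation with operator $G_n'(\cdot-a_n\theta_nM)$ and right side $f_n'(\cdot+r_n\theta_n\xi)$. Because $\Pu^+(M)\le-|\xi|$ and $b_nr_n\le a_n$, this pair again satisfies the inequality required of a test function.

Denote by $a',k',s'$ the quantities associated with $u_n'$ on the ball of radius $\rho r_n$ about $x_n+r_ny_n$. Since $\hat u_n\to u$ in $C^1_{\rm loc}$, for large $n$ we have
\[
a'\le2a_n\,a(y,\rho),\qquad k'\le Ck_n\,k(y,\rho),\qquad s'\le Cs_n\,k(y,\rho)\rho^{-\gamma}=o(a_n).
\]
In particular $(\rho r_n)^2k'\le C\rho\le1$, so $u_n'$ is a test function. Also $\rho r_n\ge\ep_n$. By the definition of $C_n$ and \eqref{e.ext}, the value of $\mathcal D$ for $u_n'$ on this ball is at most
\[
C_n\,\cE(a',s')\le\theta_na_n\,h(y).
\]
Finally, locally uniformly in $x$,
\[
\theta_n^{-1}(\hat u_n-\tilde v_n)(x)=w_n(x)+\xi\cdot Du(x)+\zeta\cdot(x-y)+\tfrac12(x-y)\cdot M(x-y)+o(1).
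\]
Letting $n\to\infty$ proves \eqref{e.lin}.

\emph{Step 5. Duality.} Let $y\in B_{3/4}$ with $w(y)>-\infty$. The maximum in \eqref{e.lin} may be taken over probability measures on the annulus $\{\rho/2\le|z|\le\rho\}$. We apply the minimax theorem, first with continuous functions decreasing to $w$, and then take a weak limit. Since $\mathcal C$ is a cone, we obtain a probability measure $\nu_y$ on the annulus such that
\begin{gather}
\int w(y+z)\,d\nu_y\ge w(y)-\rho^2h(y),\label{e.sub}\\
\int\Big(\xi\cdot\big(Du(y+z)-Du(y)\big)+\zeta\cdot z+\tfrac12z\cdot Mz\Big)\,d\nu_y\ge0\quad\text{for all }(\xi,\zeta,M)\in\mathcal C.\label{e.dual}
\end{gather}
Only finitely many integrals are involved. By Carath\'eodory's theorem we may thus take $\nu_y$ to be supported on finitely many points, at which $w(y+z)$ is finite.

For unit vectors $e$, test \eqref{e.dual} with
\[
(0,e,0),\qquad \big(0,0,e\otimes e-(d\Lambda)^{-1}I\big),\qquad (e,0,I),
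\]
all of which lie in $\mathcal C$. We find that the Markov chain $X$ started at $y_*$, with steps distributed according to $\nu_y$, forms a $\rho$-admissible pair with $u$.

By \eqref{e.sub}, $w(X_j)+\sum_{i<j}\rho^2h(X_i)$ is a submartingale up to time $T$. Moreover $w\le1$ and $w(X_T)\le0$. Using H\"older's inequality, we obtain
\[
1\le\bE\sum_{j<T}\rho^2h(X_j)\le C\rho^{-\gamma(1-\beta)}\Big(\bE\sum_{j<T}\rho^2a(X_j,\rho)^{\frac12}\Big)^{2\beta}\Big(\bE\sum_{j<T}\rho^2k(X_j,\rho)^{\frac{1-\beta}{1-2\beta}}\Big)^{1-2\beta}.
\]
Since $\beta\le\frac13$, we have $\frac{1-\beta}{1-2\beta}\le2$. Proposition~\ref{p.mart} therefore gives
\[
1\le C_\eta\,\rho^{\beta-\gamma(1-\beta)-2\beta\eta}.
\]
By \eqref{e.exps}, this is false if $\eta$ and then $\rho$ are chosen small enough.
\end{proof}

\subsection{The estimate up to the boundary}

Let $U$ be a bounded smooth domain and let $\sd$ be the distance to $\partial U$. Constants may now depend on $U$.

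\begin{proposition}\label{p.glob}
Let $u$ solve $G(D^2u)=f$ in $U$ with $u=g$ on $\partial U$, where
\[
\Lip g+\Lip f+\sup_U|f-G(0)|\le\sa\le1 .
\]
If $\ep\le1$ and $v\in C(\bar U)$ is an $(\ep,\gamma)$-supersolution of $G=f$ in $U$, then
\[
\sup_U(u-v)\le\sup_{\{\sd\le C\ep^{1-\beta}\}}(u-v)+C\,\cE(\sa,\ep^\gamma).
\]
\end{proposition}

\begin{proof}
We may assume $\ep\le\ep_0$, since otherwise the boundary layer is all of $U$ for large $C$. Take $b=\sa$ and $\nu=\frac12-\gamma>0$. There is $\phi\in C^\infty(U)\cap C(\bar U)$ with
\[
0\le\phi\le C,\qquad \Pu^-(D^2\phi)\ge\sd^{\nu-2},\qquad |D^2\phi|+\sd\,|D^3\phi|\le C\sd^{\nu-2}.
\]
Indeed, take a multiple of $\sd^\nu$, smoothed away from $\partial U$, plus a large concave paraboloid. Let $\Theta=C_1\cE(\sa,\ep^\gamma)$. It suffices to show that $u-v-\Theta\phi$ cannot attain its maximum at a point $x$ with $\sd:=\sd(x)>C_2\ep^{1-\beta}$, if $C_1$ and then $C_2$ are large.

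Suppose it does, and put $\mu=\Theta\sd^{\nu-2}$. Since $\Theta\le2C_1\ep^{\gamma(1-\beta)}$, we have $\mu\le\sd^{-3/2}$ when $C_2$ is large. Let $Q$ be the second-order Taylor polynomial of $-\Theta\phi$ at $x$, minus $c_1\mu|\cdot-x|^2$, where $c_1=(2d\Lambda)^{-1}$. Then $\Pu^+(D^2Q)\le0$.

Let $r=c\,\sd$ with $c$ small and independent of $C_1,C_2$. Then $-\Theta\phi-Q\ge\frac12c_1\mu|\cdot-x|^2$ on $\bar B_r(x)$, so
\[
\mathcal D(u+Q;x,r)\ge c_1\mu/8 .
\]
By (E2) and (E3), $|Du|\le C\sa\,\sd^{-1/2}$ in $B_{\sd/4}(x)$. Hence, for small $c$, the function $u+Q$ is a test function on $\bar B_r(x)$, with $a\le C\sa\,\sd^{-3/2}$ and $k\le C\sd^{-3/2}$. Also $r\ge\ep$. Proposition~\ref{p.int} gives
\[
\mathcal D(u+Q;x,r)\le C\,\cE(\sa,\ep^\gamma)\,\sd^{-3/2-\gamma}=C\mu/C_1 .
\]
This is a contradiction for large $C_1$.
\end{proof}

\section{Concentration of the approximate corrector}\label{s.conc}

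We call $\gamma\in(0,\frac12)$ \emph{attainable} if the conclusion of Theorem~\ref{t.cell} holds for it. The purpose of this section is to prove the following.

\begin{proposition}\label{p.boost}
Let $\frac16\le\beta<\frac13$. If $\gamma<\beta/(1-\beta)$ is attainable, then \eqref{e.cell} also holds, with constants depending only on $(d,\Lambda,\beta,\gamma)$, for the exponent
\[
\gamma':=\gamma\Big(1+\frac{1-3\beta}{48}\Big).
\]
\end{proposition}

\subsection{A good event}

\begin{lemma}\label{l.good}
Let $\gamma$ be attainable, $\eta\in(0,1)$ and $K_0\le1$. There are $c>0$ and $L_0$, depending on $(d,\Lambda,\gamma,\eta)$, such that for $L\ge L_0$ the following holds on an event $\cG$ of probability at least $1-\exp(-L^c)$. We have $|F(0,\cdot)|\le K_0$. For every ball $B\subseteq B_{L^2}$ of radius $r\ge L^\eta$ and every $|A|\le L^3$, the solution of
\[
F(A+D^2\chi,y)=\bar F(A)\ \text{ in }B,\qquad\chi=0\ \text{ on }\partial B
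\]
satisfies $|\chi|\le(1+|A|)\,r^2(L^\eta/r)^\gamma$.
\end{lemma}

\begin{proof}
Apply \eqref{e.cell} to the law of $F(A+\cdot,z+\cdot)$, which satisfies (P1) with constant $1+d\Lambda|A|$. Do this for all $z\in\Z^d\cap B_{2L^2}$, all integer radii in $[L^\eta,4L^2]$, and all $A$ in an $L^{-1}$-net of $\{|A|\le L^3\}$. These are polynomially many events, so a union bound applies. A general ball $B$ lies in one of these balls of radius at most $4r$. The comparison principle then gives $|\chi|\le C(1+|A|)r^{2-\gamma}+Cr^2/L$, which suffices for large $L$.
\end{proof}

Comparing with $P+\chi$, we obtain the following on $\cG$:
\begin{equation}\label{e.link}
\begin{minipage}{0.86\textwidth}
if $L^\eta\le r\le L$ and $F(D^2v,x+ry)\ge f(y)$ in a domain $U$ with $x+rU\subseteq B_{L^2}$, then $v$ is an $(L^\eta/r,\gamma)$-supersolution of $\bar F=f$ in $U$.
\end{minipage}
\end{equation}
The same holds for the operators $-F(-A,y)$ and $-\bar F(-A)$, which takes care of subsolutions.

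For the rest of the section, fix $\beta$ and $\gamma$ as in Proposition~\ref{p.boost}, so that \eqref{e.exps} holds. After subtracting $\bar F(0)$ and rescaling, we may assume that $\bar F(0)=0$ and $K_0=1$. The parameter $\eta$ is small, depending on $(d,\beta,\gamma)$, and $L$ is large. We write $X\lesssim Y$ if $X\le CL^{C'\eta}Y$, where $C'$ depends only on $d$ and $C$ depends on $(d,\Lambda,\beta,\gamma,\eta)$.

\begin{lemma}\label{l.approx}
Let $F\in\cG$, $B_r(x)\subseteq B_{L^2}$, $L^\eta\le r\le L$ and $s=(L^\eta/r)^\gamma$. Suppose that $|F(D^2w,y)|\le m$ in $B_r(x)$ and that, for some $\sa\le1$ and $e\ge0$,
\[
|w(y)-w(y')|\le\sa\,r|y-y'|+er^2\quad\text{on }\bar B_r(x).
\]
Then there is a solution of $\bar F(D^2u)=0$ in $B_r(x)$ with $|w-u|\le Cr^2(m+e+\cE(\sa,s))$.
\end{lemma}

\begin{proof}
Replace $w$ by $r^{-2}w(x+r\,\cdot)$ and put $\ep=L^\eta/r$. The function $g(y)=\min_{y'}(w(y')+\sa|y-y'|)$ is $\sa$-Lipschitz and within $e$ of $w$. Let $u$ solve $\bar F(D^2u)=0$ in $B_1$ with $u=g$ on $\partial B_1$. By \eqref{e.link}, Proposition~\ref{p.glob} applies to $v=w+m(1-|y|^2)$. In the boundary layer, (E2) gives
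\[
u-v\le2e+C\sa\,\ep^{(1-\beta)/2}\le2e+C\,\cE(\sa,s),
\]
since $\gamma<\frac12$ and $\sa\le1$. This bounds $u-w$ from above. The other bound is symmetric.
\end{proof}

\subsection{Regularity of the approximate corrector}

From now on $w$ denotes the unique bounded solution of
\[
L^{-2}w+F(D^2w,x)=0\quad\text{in }\R^d .
\]
It satisfies $|w|\le L^2$, and it is a $\Z^d$-stationary random field. Put $L'=L(\log L)^2$ and
\[
\Gamma(x)=\sum_{i=1}^d\cosh\Big(\frac{x_i}{\Lambda L}\Big),\qquad\text{so that}\qquad L^{-2}\Gamma+\Pu^-(D^2\Gamma)\ge0 .
\]
The second estimate below is proved by an iteration in the manner of Avellaneda and Lin \cite{AvL}; compare \cite{AL}.

\begin{lemma}\label{l.w}
For $F\in\cG$ the following hold.
\begin{enumerate}
\item[(i)] $|w|\le mL^2$ in $B_{3L'}$, for a deterministic number $m\lesssim L^{-\gamma}$.
\item[(ii)] $\osc_{B_r(x)}w\lesssim L^{1-\gamma}r$ for $x\in B_{2L'}$ and $L^{1-\gamma/2}\le r\le L$.
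\item[(iii)] For $x\in B_{L'}$ and $L^{1-\gamma/4}\le r\le L$, there is a solution of $\bar F(D^2u)=0$ in $B_r(x)$ with $|w-u|\le\omega(r)r^2$. Here $\omega(r)$ is deterministic and
\[
m\le\omega(r)\lesssim L^{-\gamma}(L/r)^{2\beta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\chi$ be the function of Lemma~\ref{l.good} for $A=0$ and the ball $B_{4L'}$. For $y\in B_{3L'}$, the function $\chi+\sup|\chi|+\Gamma(\cdot-y)$ is a supersolution of the equation for $w$, and it exceeds $L^2$ on $\partial B_{4L'}$. Hence $w(y)\le2\sup|\chi|+d\lesssim L^{2-\gamma}$. The lower bound is symmetric.

(ii) Put $O(r)=\osc_{B_r(x)}w$, $s=(L^\eta/r)^\gamma$ and $Y(r)=(m+s)r^2\lesssim L^{1-\gamma}r$. Let $\chi$ now correspond to $B_r(x)$. Applying (E1) and (E2) to $w-\chi$, we get on $\bar B_{r/2}(x)$
\[
|w(y)-w(y')|\le C(O+Y)\Big(\frac{|y-y'|}r\Big)^\sigma+2Y\le(O+Y)\Big(C_\theta\frac{|y-y'|}r+\theta\Big)+2Y
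\]
for any $\theta\in(0,\frac18)$. We use Lemma~\ref{l.approx} on $B_{r/2}(x)$ with $\sa=2C_\theta(O+Y)/r^2$, provided this is at most $1$. By Young's inequality, $\cE(\sa,s)\le\delta\sa+C_\delta s$ for any $\delta>0$. So $w$ is within $C\theta O+C_\theta Y$ of a solution of $\bar F(D^2u)=0$ in $B_{r/2}(x)$. The gradient bound in (E3) then gives
\[
O(\theta r)\le C\theta\,O(r)+C_\theta Y(r),
\]
with $C$ independent of $\theta$. Fix $\theta$ with $C\theta\le\frac12\theta^{1-\eta}$. Starting from (i) at $r=L$, induction gives $O(r)\lesssim L^{1-\gamma}r$. The proviso holds at each step, since $\sa\lesssim L^{1-\gamma}/r\le L^{-\gamma/2}$ and $\eta$ is small.

(iii) By (i) and (ii), $|w(y)-w(y')|\lesssim L^{1-\gamma}(|y-y'|+L^{1-\gamma/2})$ on $\bar B_r(x)$. So Lemma~\ref{l.approx} applies with
\[
\sa\lesssim L^{-\gamma}(L/r),\qquad e\lesssim L^{-\gamma},\qquad s\lesssim L^{-\gamma}(L/r)^\gamma .
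\]
It remains to note that $\beta+\gamma(1-\beta)\le2\beta$.
\end{proof}

\subsection{Changing the medium on plates}

Set
\[
K=\lfloor L^{\gamma/48}\rfloor,\qquad R=L/K,\qquad \rho=L/K^3,\qquad \rho_0=L/K^{12}\ge L^{1-\gamma/4}.
\]
A \emph{block} is a cube $R(z+[0,1)^d)$, $z\in\Z^d$, which meets $B_{L'}$. There are $N\lesssim K^d$ blocks. The hyperplanes $\{x_1\in\rho\Z\}$ cut each block into $K^2$ \emph{plates}. The \emph{core} of a plate is the set of its points at distance at least $1$ from its boundary.

Given $F,F'\in\Omega$, we say that a plate is \emph{changed} if $F$ and $F'$ differ somewhere on its core. Let $n_Q$ be the number of changed plates in the block $Q$, and let $\|n\|=(\sum_Qn_Q^d)^{1/d}$.

\begin{lemma}\label{l.sens}
If $F,F'\in\cG$ have approximate correctors $w,w'$, then
\[
L^{-2}|w(0)-w'(0)|\lesssim L^{-\gamma}\big(K^{6\beta-3}\|n\|+K^{-1}\big).
\]
\end{lemma}

\begin{proof}
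Let $\Sigma$ be the union of those hyperplanes $\{x_1=j\rho\}$ and $\{x_i=jR\}$, $j\in\Z$, that meet $B_{L'}$. Their number is $\lesssim K^3$.

\emph{Step 1. A barrier.} Given a constant $C_1$, we construct $\Phi\in C^2(B_{L'})\cap C(\bar B_{L'})$ such that $\Phi\le0$, $\Pu^+(D^2\Phi)\le0$, and
\begin{equation}\label{e.Phi}
\Pu^+(D^2\Phi)\le
\begin{cases}
-C_1\omega(\rho_0)&\text{within distance }2\rho_0\text{ of }\Sigma,\\
-C_1\omega(\rho)&\text{within distance }\rho\text{ of a changed plate}.
\end{cases}
\end{equation}
Let $\varphi_r(t)=r\sqrt{r^2+t^2}$. It is convex, with $|\varphi_r'|\le r$, and $\varphi_r''\ge c$ for $|t|\le2r$. We add up the following functions.

For each hyperplane $\{x_i=t\}$ of $\Sigma$, take $C\omega(\rho_0)\varphi_{\rho_0}(x_i-t)$. Its size on $B_{L'}$ is at most $C\omega(\rho_0)\rho_0L'$.

For each changed plate $Q\cap\{t\le x_1<t+\rho\}$, take $C\omega(\rho)\varphi_\rho(x_1-t)\zeta_Q(x)$. Here $\zeta_Q\ge0$ is a smooth cutoff at scale $R$, equal to $1$ on $3Q$ and supported in $5Q$. This function has size at most $C\omega(\rho)\rho R$. Its Hessian is a nonnegative matrix, as large as \eqref{e.Phi} requires near the plate, plus an error bounded by $C\omega(\rho)(\rho/R)\mathbf 1_{5Q}$.

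To absorb these errors, choose a smooth function $h$ with
\[
h\ge C\omega(\rho)\frac\rho R\sum_Qn_Q\mathbf 1_{5Q},\qquad \|h\|_{L^d}\le C\omega(\rho)\rho\|n\| .
\]
Add the solution of $\Pu^+(D^2\Phi_0)=-h$ in $B_{L'}$ with zero boundary values. It is $C^2$ by the Evans--Krylov theorem, and $|\Phi_0|\le CL'\|h\|_{L^d}$ by the ABP estimate.

Since $\Pu^+$ is subadditive, the sum has the required properties after we subtract a constant. Moreover, as $\beta\le\frac13$,
\begin{equation}\label{e.size}
L^{-2}\sup|\Phi|\lesssim\omega(\rho)\frac\rho L\|n\|+K^3\omega(\rho_0)\frac{\rho_0}L
\lesssim L^{-\gamma}\big(K^{6\beta-3}\|n\|+K^{-1}\big).
\end{equation}

\emph{Step 2. Comparison.} We claim that $w-w'+\Phi-\Gamma\le0$ in $B_{L'}$ if $C_1$ is large. Evaluating at $0$ and using symmetry, this proves the lemma.

Suppose instead that this function has a positive maximum over $\bar B_{L'}$ at $x$. Then $\Gamma(x)<(w-w')(x)\le2mL^2$. Hence $|x|\le CL\log L$, the ball $B_L(x)$ lies in $B_{L'}$, and $|D^2\Gamma|\le Cm$ in that ball.

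Assume first that $x$ is within distance $1$ of $\Sigma$, or lies in a changed plate. Let $r=\rho_0$ or $r=\rho$, respectively, and let $u,u'$ be given by Lemma~\ref{l.w}(iii). By (E1) and \eqref{e.Phi}, the function $\psi=u-u'+\Phi-\Gamma$ satisfies
\[
\Pu^-(D^2\psi)\le-(C_1-C)\,\omega(r)\quad\text{in }B_r(x).
\]
By the maximum principle, $\sup_{B_r(x)}\psi\ge\psi(x)+c(C_1-C)\omega(r)r^2$. But the choice of $x$ gives $\sup_{B_r(x)}\psi\le\psi(x)+4\omega(r)r^2$. This is a contradiction for large $C_1$.

Otherwise $F=F'$ near $x$. By (E1), $L^{-2}(w-w')+\Pu^-(D^2(w-w'))\le0$ there. Testing with $\Gamma-\Phi$ gives $(w-w')(x)\le\Gamma(x)$, which is again a contradiction.
\end{proof}

The next lemma uses the sequential coupling of Marton \cite{M}.

\begin{lemma}\label{l.couple}
Let $E,E'$ be events with $\P[E]\ge e^{-H}$ and $\P[E']\ge\frac13$, where $H\ge1$. Then there are $F\in E$ and $F'\in E'$ with
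\[
\|n\|\le2K\sqrt{5H}+N^{1/d}\log(10N).
\]
\end{lemma}

\begin{proof}
The space $\Omega$ is a Borel subset of $C(\Sy\times\R^d)$, so regular conditional laws exist. Enumerate the plates, and let $Y_i$ be the restriction of $F$ to the $i$th core. By (P3), the $Y_i$ are independent under $\P$.

Let $p_i$ be the total variation distance between the law of $Y_i$ under $\P$ and its conditional law, given $Y_1,\dots,Y_{i-1}$, under $\P[\,\cdot\,|E]$. The relative entropy of $\P[\,\cdot\,|E]$ with respect to $\P$ is at most $H$. By the chain rule for entropy and Pinsker's inequality, $\sum_ip_i^2$ has mean at most $H/2$ under $\P[\,\cdot\,|E]$.

Construct pairs $(Y_i,Y_i')$ successively, by maximal couplings of these two laws. Then sample $F$ given $(Y_i)$ and $F'$ given $(Y_i')$, so that $F$ has law $\P[\,\cdot\,|E]$ and $F'$ has law $\P$. Given the past, the $i$th plate is changed with probability $p_i$. Since $1+(e-1)p\le e^{2p}$, the variable $\exp(n_Q-2\sum_{i\in Q}p_i)$ has mean at most $1$.

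By Markov's inequality, with probability at least $\frac13-\frac1{10}-\frac1{10}>0$ we have $F\in E$, $F'\in E'$, and
\[
\sum_ip_i^2\le5H,\qquad n_Q\le2\sum_{i\in Q}p_i+\log(10N)\quad\text{for every }Q .
\]
As $d\ge2$ and each block has $K^2$ plates,
\[
\Big(\sum_Q\Big(\sum_{i\in Q}p_i\Big)^d\Big)^{1/d}\le\Big(\sum_Q\Big(\sum_{i\in Q}p_i\Big)^2\Big)^{1/2}\le K\Big(\sum_ip_i^2\Big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{The proof of Proposition \ref{p.boost}}

\emph{Step 1. Fluctuations.} Let $\mu$ be a median of $L^{-2}w(0)$, and put
\[
E=\cG\cap\{L^{-2}w(0)>\mu+L^{-\gamma'}\},\qquad E'=\cG\cap\{L^{-2}w(0)\le\mu\}.
\]
Then $\P[E']\ge\frac13$. Suppose that $\P[E]\ge\exp(-L^\eta)$. Lemma~\ref{l.couple} provides $F\in E$ and $F'\in E'$ with $\|n\|\lesssim K$. Since $2-6\beta\le1$, Lemma~\ref{l.sens} gives
\[
L^{-\gamma'}\lesssim L^{-\gamma}K^{6\beta-2}\lesssim L^{-\gamma-\gamma(1-3\beta)/24}.
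\]
This is false if $\eta$ is small and $L$ is large. Hence $\P[E]<\exp(-L^\eta)$. The lower tail is treated in the same way.

On $\cG$, Lemma~\ref{l.w}(ii) gives $L^{-2}\osc_{B_{\sqrt d}}w\lesssim L^{-3\gamma/2}$, which is at most $L^{-\gamma'}$. By stationarity and a union bound over integer translates, with probability at least $1-C\exp(-L^c)$ the function $\tilde w=w-\mu L^2$ satisfies
\begin{equation}\label{e.conc}
|\tilde w|\le2L^{2-\gamma'},\qquad |F(D^2\tilde w,x)+\mu|\le2L^{-\gamma'}\qquad\text{in }B_{L^2}.
\end{equation}

\emph{Step 2. The median.} With positive probability, \eqref{e.conc} holds and $|\chi_{L^2}|\le CL^{4-2\gamma}$. Recall that $\bar F(0)=0$. Comparing $\tilde w-\chi_{L^2}$ with paraboloids in $B_{L^2}$, by means of (E1), we find
\[
|\mu|\le2L^{-\gamma'}+CL^{-4}\big(L^{2-\gamma'}+L^{4-2\gamma}\big)\le CL^{-\gamma'} .
\]
Since $\mu$ is deterministic, this bound always holds. Whenever \eqref{e.conc} holds, the same comparison for $\tilde w-\chi_L$ in $B_L$ now gives $|\chi_L|\le CL^{2-\gamma'}$. Bounded values of $L$ are covered by enlarging $C$. \qed

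\section{The proofs of Theorems \ref{t.main} and \ref{t.cell}}\label{s.proofs}

\begin{proof}[Proof of Theorem \ref{t.cell}]
Rescale so that $K_0=1$. Theorem~\ref{t.AS}, with $U=B_1$, $f=\bar F(0)$ and $g=0$, shows that some $\gamma>0$ depending only on $(d,\Lambda)$ is attainable. Any smaller exponent is then attainable too. Fix $\beta\in[\frac16,\frac13)$. Proposition~\ref{p.boost} multiplies the exponent by a fixed factor greater than $1$, as long as it is below $\beta/(1-\beta)$. After finitely many steps we find that $\beta/(1-\beta)$ is attainable. This number tends to $\frac12$ as $\beta\to\frac13$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Rescale so that $K_0=\frac12$, and extend $f$ to $\R^d$ with the same Lipschitz constant. We may assume that $\ep$ is small. Take $\beta=\frac13$, and choose $\gamma<\frac12$ and $\eta>0$ with $\frac23\gamma(1-\eta)\ge\alpha$. Then \eqref{e.exps} holds, and $\gamma$ is attainable by Theorem~\ref{t.cell}.

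Let $\cG$ be the event of Lemma~\ref{l.good} with $L=\ep^{-1}$. It does not depend on $f$ or $g$. Put $\ep'=\ep^{1-\eta}$. On $\cG$, by \eqref{e.link} with $r=L$, the function $u^\ep$ is an $(\ep',\gamma)$-supersolution of $\bar F=f$ in $U$. We apply Proposition~\ref{p.glob} with $\sa=1$, and estimate both $u$ and $u^\ep$ in the boundary layer by (E2). This gives
\[
\sup_U(u-u^\ep)\le C(\ep')^{1/3}+C(\ep')^{2\gamma/3}\le C\ep^\alpha .
\]
The same argument for $-u^\ep$, $-u$ and the operator $-F(-A,x)$ bounds $u^\ep-u$.
\end{proof}

\section{Further remarks and open problems}\label{s.remarks}

\subsection{Is the exponent optimal?}

The number $\frac13$ appears independently in the two halves of the proof. In Section~\ref{s.conc}, plates give a gain exactly when $6\beta<2$. In Section~\ref{s.comp}, H\"older's inequality requires $\beta\le\frac13$, so a better rate for the cell problem would not improve our argument.

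The second restriction corresponds to a definite scenario. Both estimates of Proposition~\ref{p.mart} would be saturated if the martingale spent a fraction $r^{2/3}$ of its time where $a\approx k\approx r^{-1/3}$. At $r=\ep$, this would produce an error of order $\ep^{1/3}$. For this reason we expect that no exponent above $\frac13$ is valid for all $d$ and $\Lambda$. This is only a heuristic, and we prove no lower bound here.

\subsection{Constants and probabilities}

The exponent $\alpha$ is universal, but the constants $C$ and $c$ are not. They depend on $\Lambda$ through Theorem~\ref{t.AS}, the H\"older exponent $\sigma$ and a compactness argument. Our probability bound is also weaker than the bound $\exp(-\ep^{-p})$, $p<d$, which \cite{AS} obtains with a small exponent $\alpha$.

\begin{question}
Given $p\in(0,d)$, what is the largest $\alpha$, independent of $\Lambda$, such that the error is at most $C\ep^\alpha$ outside an event of probability $C\exp(-\ep^{-p})$?
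\end{question}

\end{document}
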